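# A power improvement for lattice sphere packings in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $c>0$ such that, for all large $n$, the space $\mathbb R^n$ has a lattice sphere packing of density at least $n^{2+c}2^{-n}$. The best previous bound was of order $n^2\log\log n\cdot 2^{-n}$. The lattices are invariant under a product of non-abelian groups of odd order.

## 1. Introduction

Let $\Delta_n$ be the supremum of the densities of lattice sphere packings in $\mathbb R^n$. Rogers [14] proved $\Delta_n\gg n2^{-n}$. Venkatesh [17] used cyclotomic symmetry to gain a factor $\log\log n$ in infinitely many dimensions. For non-lattice packings, Campos, Jenssen, Michelen and Sahasrabudhe [3] reached the order $n\log n\cdot2^{-n}$. Klartag [12] then proved $\Delta_n\gg n^22^{-n}$.

Abuya, Gargava and Zhao [1] combined the methods of Klartag and Venkatesh to obtain
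$$\Delta_n\gg n^2\log\log n\cdot 2^{-n}$$
for infinitely many $n$. Gargava, Gröbner and Simkin [6] extended this to all large $n$. To our knowledge this is the best previous bound, for lattice and non-lattice packings alike.

**Theorem 1.** *There is an absolute constant $c>0$ such that $\Delta_n\ge n^{2+c}\,2^{-n}$ for all sufficiently large $n$.*

This disproves the conjectured bound $\Delta_n\le n^2(\log n)^{O(1)}2^{-n}$, which is attributed to Venkatesh in [1] and raised as a possibility in [12]. It does not contradict the weaker conjecture that $2^n\Delta_n$ grows polynomially. Our $c$ is very small, and we do not optimize it.

Suppose that a finite group $G$ acts on a random lattice, and that the $G$-invariant quadratic forms have $N$ degrees of freedom. An orbit of lattice vectors imposes only one constraint on an invariant ellipsoid. One therefore aims for density about $|G|N2^{-n}$. The obstacle is that certain proper subspaces may contain very many short vectors. The next theorem avoids this obstacle while making $|G|N$ much larger than $n^2$.

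For a lattice $\Lambda$ and a subspace $U$ spanned by vectors of $\Lambda$ (a *rational* subspace), put
$$h_\Lambda(U)=2\log\operatorname{covol}(\Lambda\cap U),\qquad h_\Lambda(0)=0.$$

**Theorem 2.** *There are absolute constants $P>1$ and $a\in\mathbb N$ with the following property. For every large multiple $r$ of $a$, some group $G$ of odd order acts by isometries on a lattice $\Lambda_0$ of covolume one, in a Euclidean space $V_0$ of dimension $d$, so that:*

*(a) $V_0$ contains the regular representation, $P^r\le d\le P^{3r}$, and nonzero vectors of $\Lambda_0$ have length at least $1/d$;*

*(b) $|G|\dim\operatorname{End}_G(V_0)\ge 1.04^r d^2/4$;*

*(c) every rational $\operatorname{End}_G(V_0)$-invariant subspace $U$ of dimension $0<k<d$ satisfies*
$$h_{\Lambda_0}(U)\ge k\log(d/k)+1/d.$$

Section 3 shows that a slight rescaling of $\mathbb Z[G]$ satisfies an inequality like (c) with a margin proportional to $k$. Sections 4 and 5 add a proportion of other lattices that is much smaller than this margin, but still increases $\dim\operatorname{End}_G$ exponentially in $r$. Section 6 deduces Theorem 1.

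**Sources of ideas.** The gain from the concavity of $\log\det$ is Klartag's [12], and its combination with symmetry is from [1]. For cyclic groups, gluing, componentwise rescaling and a criterion of type (c) appear in [6], as does the padding by trivial representations. We replace Brownian motion by Šidák's inequality, used as in discrepancy theory [9]. Our mean value lemma adapts the argument for lifts of codes in [7].

Logarithms are natural unless a base is shown. Terms $k\log(\cdot/k)$ are zero when $k=0$.

## 2. Standard facts

Let $\Lambda$ be a full-rank lattice in a Euclidean space $V$, and let $U$ be a rational subspace of dimension $k$.

**(H1)** $h_\Lambda(U)=h_\Lambda(V)+h_{\Lambda^*}(U^\perp)$, where $\Lambda^*$ is the dual lattice.

**(H2)** Let $V=V_1\oplus\dots\oplus V_l$ be an orthogonal rational decomposition, and let $U=\bigoplus U_i$ with $U_i\subset V_i$. Let $\Lambda_i$ be the projection of $\Lambda\cap(V_1\oplus\dots\oplus V_i)$ to $V_i$. Then $h_\Lambda(U)\ge\sum_i h_{\Lambda_i}(U_i)$. Indeed, the successive quotients of $\Lambda\cap U$ project onto finite-index subgroups of the lattices $\Lambda_i\cap U_i$.

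**(H3)** If the isometry group of $\Lambda$ acts irreducibly, then $h_\Lambda(U)\ge k\,h_\Lambda(V)/\dim V$. Indeed, there is a unique largest subspace minimizing $h_\Lambda/\dim$ (see [10]). It is invariant, so it equals $V$.

**(H4)** Suppose $V\subset\mathbb R^X$ and $\Lambda\subset\mathbb Z^X$. Let $\Pi$ be the matrix of the orthogonal projection onto $U$. Call a $k$-set $B\subset X$ a *base* if its coordinate functionals are independent on $U$. The corresponding minor $m_B$ of a basis matrix of $\Lambda\cap U$ is a nonzero integer, and
$$h_\Lambda(U)=2\log|m_B|-\log\det\Pi_B .$$
Here $\Pi_B$ is the principal submatrix. The numbers $\det\Pi_B$ define the determinantal probability measure on bases, for which $\mathbb P(F\subset B)=\det\Pi_F$ for every $F\subset X$; see [13].

## 3. The group and its regular lattice

### 3.1. A strengthened Hadamard bound

Let $G$ be a finite group. A *projection* is an element $\mathsf e\in\mathbb Q[G]$ with $\mathsf e^2=\mathsf e$ and $\mathsf e(g^{-1})=\mathsf e(g)$. It acts as an orthogonal projection in every orthogonal representation. For $\mathsf e\ne0$ put
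$$\delta=\mathsf e(1),\qquad \rho(g)=\mathsf e(g)/\delta,\qquad \tau=\delta\sum_g\rho(g)^2\bigl(1-\rho(g)^2\bigr).$$
On $\mathbb R[G]$, the matrix of $\mathsf e$ is $\Pi_{xy}=\delta\rho(xy^{-1})$, and its rank is $k=\delta|G|$. Thus $|\rho|\le1$, $\delta\sum\rho^2=1$ and $\delta\sum\rho^4=1-\tau$.

**Lemma 3.** $h_{\mathbb Z[G]}(\mathsf e\mathbb R[G])\ge k\log(1/\delta)+\tau k/10$.

*Proof.* Let $B$ be a determinantal random base, and write $\Pi_B=\delta(I+R)$. The matrix $R$ has zero diagonal, and its eigenvalues $\lambda$ exceed $-1$. By (H4), it suffices to prove
$$\mathbb E\sum_\lambda\bigl(\lambda-\log(1+\lambda)\bigr)\ge\tau k/10.$$

Write $u=\rho(xy^{-1})$, $v=\rho(yz^{-1})$ and $w=\rho(zx^{-1})$. The inclusion probabilities give
$$\mathbb E\operatorname{Tr}R^2=\delta^2\sum_{x,y}u^2(1-u^2)=\tau k,$$
$$\mathbb E\operatorname{Tr}R^3=\delta^3\sum_{x,y,z}uvw\,(1-u^2-v^2-w^2+2uvw).$$
Terms with repeated indices vanish. Since $\Pi^2=\Pi$, we have $\delta\sum_z vw=u$. Hence
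$$\delta^3\sum uvw=k,\qquad \delta^3\sum u^3vw=(1-\tau)k,\qquad \delta^3\sum u^2v^2w^2\le\delta^3\sum u^2v^2=k.$$
So $\mathbb E\operatorname{Tr}R^3\le3\tau k$. For $\lambda>-1$,
$$\lambda-\log(1+\lambda)\ge\frac{\lambda^2}{2(2+\lambda)}\ge\frac{8\lambda^2-\lambda^3}{50}.$$
Sum over the eigenvalues and take expectations. ∎

### 3.2. The group

We use a sieve theorem of Heath-Brown [11, Lemma 1]. There are $\gg P/\log^2P$ primes $p\le P$ with $p\equiv3\pmod4$ such that $q=(p-1)/2$ is either prime or a product of two primes, each at least $q^{1/4}$.

Discard those with $p<P^{0.9}$. For large $P$, each remaining number $pq$ has at most three prime factors, all exceeding $P^{1/5}$. It therefore shares a factor with only $O(P^{4/5})$ of the others. Greedy selection gives at least $P^{1/10}$ primes for which the odd numbers $pq$ are pairwise coprime.

Fix a sufficiently large absolute constant $P$, and put $L=\log P$. Fix $a$ of these primes, where $a\ge4000L$ and $100\mid a$. Let $p_1,\dots,p_r$ list each of them $m$ times, so $r=am$. **From now on $P$ and $a$ are fixed, and $m$ is sufficiently large.** Put
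$$q_i=\frac{p_i-1}2,\qquad A_i=\{x\mapsto ux+v:\ u\in(\mathbb F_{p_i}^\times)^2,\ v\in\mathbb F_{p_i}\},\qquad G=\prod_{i=1}^rA_i .$$
The group $A_i$ has order $p_iq_i$. It has $q_i$ linear characters and two irreducible characters of degree $q_i$. The latter two are the constituents of the space of functions on $\mathbb F_{p_i}$ with sum zero.

Collecting equal primes gives $G=G_1\times\dots\times G_a$, with factors of pairwise coprime odd orders. Set
$$Q=\max_\nu|G_\nu|\le P^{2m},\qquad\sigma=Q^{-3}.$$
Let $\mathbb E_\chi$ denote the average over irreducible complex characters of $G$, with weights $\mu(\chi)=\chi(1)^2/|G|$. Define
$$z(\chi)=\sigma\sum_{\nu=1}^a\bigl(|G_\nu|\,\mathbf 1[G_\nu\subset\ker\chi]-1\bigr).$$
Then $\mathbb E_\chi z=0$ and $-a\sigma\le z\le0.1$. For a projection $\mathsf e$, put $x(\chi)=\chi(\mathsf e)/\chi(1)\in[0,1]$. Then $\mathbb E_\chi x=\delta$.

**Lemma 4.** *If $0<\delta\le0.9$, then*
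$$|G|^{-1}h_{\mathbb Z[G]}(\mathsf e\mathbb R[G])+\mathbb E_\chi[xz]\ge\delta\log(1/\delta)+\sigma\delta .$$

*Proof.* If $\tau\ge Q^{-2}$, this follows from Lemma 3, since $Q^{-2}/10-a\sigma\ge\sigma$. Assume $\tau<Q^{-2}$. We first show that $\mathsf e$ is close to the average over a subgroup.

Choose unit vectors $v_g$ with $\langle v_g,v_{g'}\rangle=\rho(gg'^{-1})$. Put $\alpha(g)=\arccos|\rho(g)|$. The triangle inequality for angles between lines gives $|\alpha(gg')-\alpha(g')|\le\alpha(g)$. The weights $\omega(g)=\delta\rho(g)^2$ form a probability measure, and
$$\tau=\sum_g\omega(g)\sin^2\alpha(g)=\delta\sum_g\cos^2\alpha(g)\sin^2\alpha(g).$$
So $K=\{\alpha\le\pi/16\}$ satisfies $\delta|K|\ge\omega(K)\ge1/2$. If $\alpha(g)\in(\pi/8,\pi/4]$, then $\alpha\in[\pi/16,5\pi/16]$ on $Kg$. This would bound $\tau$ below by a positive absolute constant, which is impossible for large $Q$. Hence $H=\{\alpha\le\pi/8\}$ is a subgroup.

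Let $s=\operatorname{sign}\rho$. For $g,g'\in H$, consecutive vectors in the list $v_1,\ s(g')v_{g'},\ s(g)s(g')v_{gg'}$ make angles at most $\pi/8$. Thus $s$ is a homomorphism on $H$. Since $|H|$ is odd, $\rho>0$ on $H$.

Using $\sin^2(\pi/8)>1/7$ and $\cos^2(\pi/8)>1/2$, we obtain
$$1-7\tau\le\omega(H)\le\delta|H|=\omega(H)+\delta\sum_H\sin^2\alpha\le1+2\tau. \tag{1}$$
As $\delta\le0.9$, the subgroup $H$ is nontrivial. By coprimality, an element of prime order in $H$ lies in a single $G_\nu$. So $|G_\nu\cap H|\ge3$ for some $\nu$.

Let $\mathsf e_H$ and $\mathsf e_\nu$ be the averaging projections of $H$ and $G_\nu$; the latter is central. Write $\operatorname{tr}f=f(1)$. This trace is nonnegative on a product of two projections. Since $\rho\ge\rho^2$ on $H$, we have $\operatorname{tr}(\mathsf e\mathsf e_H)\ge\omega(H)/|H|$. Consequently,
$$\operatorname{tr}(\mathsf e_\nu\mathsf e)\ge\operatorname{tr}(\mathsf e_\nu\mathsf e\mathsf e_H)\ge\operatorname{tr}(\mathsf e_\nu\mathsf e_H)-\operatorname{tr}((1-\mathsf e)\mathsf e_H)\ge\frac1{|H|}\left(\frac{|G_\nu\cap H|}{|G_\nu|}-7\tau\right).$$
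Together with (1), this gives
$$\mathbb E_\chi[xz]=\sigma\sum_\nu\bigl(|G_\nu|\operatorname{tr}(\mathsf e_\nu\mathsf e)-\delta\bigr)\ge\frac\sigma{|H|}\left(2-\frac{9a}Q\right)\ge\sigma\delta .$$
Lemma 3 completes the proof. ∎

## 4. Tensor products of Craig lattices

Let $p$ be one of our primes, and let $W_p\subset\mathbb R^{\mathbb F_p}$ be the space of functions with sum zero. Put $(\partial v)(x)=v(x)-v(x-1)$. Let $C_0$ be the orthogonal projection of $\mathbb Z^{\mathbb F_p}$ onto $W_p$. Put $C_s=\partial^sC_0$ for $0\le s\le p-1$. These are Craig's lattices [4]. For $s\ge1$ they lie in $\mathbb Z^{\mathbb F_p}$.

Identify $\zeta_p^x$ with the projection of $\mathbf 1_{\{x\}}$. Then $C_s$ is the ideal $(1-\zeta_p)^s$ of $\mathbb Z[\zeta_p]$. It is invariant under the full affine group of $\mathbb F_p$, and
$$h_{C_s}(W_p)=(2s-1)\log p. \tag{2}$$
The vectors $\eta_j=(1-\zeta_p)^j$, for $0\le j\le p-2$, form a basis of $C_0$. Since $(p)=(1-\zeta_p)^{p-1}$, comparison of indices shows that
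$$C_s\text{ has the basis }\{p\eta_j:j<s\}\cup\{\eta_j:j\ge s\}. \tag{3}$$

Let $J=\lfloor\log_2p\rfloor$, so $J\ge\log p$. Choose a random $s$ uniformly from the list consisting of $J$ zeros and the $J$ numbers $1,2,4,\dots,2^{J-1}$. For $0\le j\le p-2$,
$$2\log p\cdot\mathbb P(s>j)\ge\log2\cdot\bigl(J-\lceil\log_2(j+1)\rceil\bigr)\ge\log\frac p{4(j+1)}. \tag{4}$$

In the next lemma it is essential that the loss per tensor factor does not grow with $P$.

**Lemma 5.** *Let $R\subset[r]$, let $Y$ be a finite set, and put $V=\bigotimes_{i\in R}W_{p_i}\otimes\mathbb R^Y$. Choose the $s_i$ independently as above, and put $C(\mathbf s)=\bigotimes_{i\in R}C_{s_i}\otimes\mathbb Z^Y$. Let $U\subset V$ be a rational subspace of dimension $k$, invariant under a transitive group of permutations of $Y$. Then*
$$\mathbb E_{\mathbf s}\,h_{C(\mathbf s)}(U)\ge k\log\frac{\dim V}k-3|R|k .$$

*Proof.* Assume $k>0$.

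**Step 1: coordinates.** Define $\iota:W_p\to\mathbb R^{\mathbb F_p^2}$ by $(\iota v)(x,y)=v(x)-v(y)$. This map multiplies squared lengths by $2p$ and sends $C_0$ to integer vectors. Put
$$R_p=\{i\in R:p_i=p\},\qquad X_p=(\mathbb F_p^2)^{R_p},\qquad X=\prod_pX_p\times Y.$$
We also write $\iota$ for tensor products of these maps. Then $\iota C(\mathbf s)\subset\mathbb Z^X$.

**Step 2: a support bound.** Fix $p$. For $\mathbf j\in\{0,\dots,p-2\}^{R_p}$, let $\phi_{\mathbf j}$ be the functional giving the coefficient of $\bigotimes_i\eta_{j_i}$. Put $\|\mathbf j\|=\prod_i\bigl((j_i+1)/p\bigr)$.

Suppose $v\in C_0^{\otimes R_p}$ is not divisible by $p$. Let $\mathbf j$ be lexicographically least with $p\nmid\phi_{\mathbf j}(v)$. We claim that $\iota v$ is nonzero modulo $p$ on at least a proportion $\|\mathbf j\|$ of $X_p$. This is a version of the footprint bound [8].

For one factor, $v$ is the projection of $\sum_l\phi_l(v)\partial^l\mathbf 1_{\{0\}}$. Modulo $p$ we have $\mathbf 1_{\{0\}}(x)=1-x^{p-1}$, so this sum is a polynomial of degree exactly $p-1-j\ge1$. It takes each value at most $p-1-j$ times, which proves the claim.

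For several factors, write $v=\sum_l\eta_l\otimes v_l$ and apply induction to $v_{j_1}$. At each point $x'$ with $(\iota v_{j_1})(x')\not\equiv0$, apply the one-factor case to $\sum_l(\iota v_l)(x')\eta_l$. The claim follows.

Now let $Z\subset X_p$, and let $K_Z$ consist of those $v\in C_0^{\otimes R_p}$ for which $\iota v$ is supported in $Z$. This sublattice is primitive. By the claim, the $\phi_{\mathbf j}$ with $\|\mathbf j\|\le|Z|/|X_p|$ span the dual of $K_Z/pK_Z$. Nakayama's lemma gives:

$(*)$ Every integer-valued linear functional on $K_Z$ is a $\mathbb Z_{(p)}$-linear combination of the $\phi_{\mathbf j}$ with $\|\mathbf j\|\le|Z|/|X_p|$.

**Step 3: a random base.** Write $\mathrm{ev}_x$ for the functional $v\mapsto(\iota v)(x)$ on $U$. Following [5], let $\rho\in\mathbb R^X$ be the point of least Euclidean norm in the convex hull of the indicators of bases of $\iota U$. By uniqueness and transitivity, $\rho$ does not depend on the $Y$-coordinate.

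Choose a random base $B$ with $\mathbb P(x\in B)=\rho(x)$. Every base in its support minimizes $\sum_{x\in B}\rho(x)$. By basis exchange, each $\mathrm{ev}_{x'}$ is therefore a linear combination of the $\mathrm{ev}_x$ with $x\in B$ and $\rho(x)\le\rho(x')$. Thus, for every $\lambda$,
$$U_\lambda:=\{v\in U:\operatorname{supp}\iota v\subset\{\rho\ge\lambda\}\}=\bigcap_{x\in B,\ \rho(x)<\lambda}\ker\mathrm{ev}_x. \tag{5}$$

Let $u_p(x)$ be the proportion of the $X_p$-fibre through $x$ on which $\rho\ge\rho(x)$. The mean $\bar\rho_p(x)$ of $\rho$ on this fibre is at least $u_p(x)\rho(x)$. Subadditivity of entropy on a product space [2, Theorem 4.10] is the first inequality in
$$\sum_x\rho(x)\log\frac{\rho(x)|X|}k\le\sum_p\sum_x\rho(x)\log\frac{\rho(x)}{\bar\rho_p(x)}\le\sum_p\sum_x\rho(x)\log\frac1{u_p(x)}. \tag{6}$$
The factor $Y$ contributes nothing, because $\rho$ is constant along it.

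**Step 4: divisibility of the minor.** Fix $B$ in the support, and fix $p$. Let $\phi_{\mathbf j,x}$ be the functional on $U$ that restricts $\iota v$ to the $X_p$-fibre through $x$ and applies $\phi_{\mathbf j}\circ\iota^{-1}$. By (3), its values on $U\cap C(\mathbf s)$ are integers divisible by $p^{\#\{i\in R_p:\,s_i>j_i\}}$.

For $x\in B$, statement $(*)$ gives a $\mathbb Z_{(p)}$-combination $f_x$ of the $\phi_{\mathbf j,x}$ with $\|\mathbf j\|\le u_p(x)$ that agrees with $\mathrm{ev}_x$ on $U_{\rho(x)}$. By (5), $f_x-\mathrm{ev}_x$ is a combination of the $\mathrm{ev}_{x'}$ with $x'\in B$ and $\rho(x')<\rho(x)$. This change of functionals is unitriangular, so
$$\bigwedge_{x\in B}f_x=\bigwedge_{x\in B}\mathrm{ev}_x .$$

Expand the left side multilinearly. Among the resulting wedge products, choose one of least $p$-adic valuation on a fixed rational basis of $U$. We obtain indices $\mathbf j(x)$ with $\|\mathbf j(x)\|\le u_p(x)$ such that $\bigwedge\mathrm{ev}_x$ is a $\mathbb Z_{(p)}$-multiple of $\bigwedge\phi_{\mathbf j(x),x}$. These indices do not depend on $\mathbf s$.

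Evaluate on a basis of $U\cap C(\mathbf s)$. The minor $m_B(\mathbf s)$ then has $p$-adic valuation at least $\sum_{x\in B}\#\{i\in R_p:s_i>j_i(x)\}$. Sum over $p$ and use (4):
$$\mathbb E_{\mathbf s}\,2\log|m_B(\mathbf s)|\ge\sum_{x\in B}\sum_p\log\frac1{u_p(x)}-k|R|\log4. \tag{7}$$

**Step 5: conclusion.** Let $\Pi$ be the projection onto $\iota U$. Hadamard's inequality gives $\det\Pi_B\le\prod_{x\in B}\Pi_{xx}$. Average (H4) over $B$ and $\mathbf s$, and use (6) and (7):
$$\mathbb E_{\mathbf s}h_{\iota C(\mathbf s)}(\iota U)\ge k\log\frac{|X|}k+\sum_x\rho(x)\log\frac{\rho(x)}{\Pi_{xx}}-k|R|\log4 .$$
The middle sum is nonnegative, because $\sum\rho(x)=\sum\Pi_{xx}=k$. Undoing $\iota$ subtracts $k\sum_{i\in R}\log(2p_i)$. Finally, $|X|/\prod_{i\in R}p_i\ge\dim V$ and $\log8<3$. ∎

## 5. Proof of Theorem 2

### 5.1. Building blocks

For each $i$, using the prime $p_i$ and $J_i=\lfloor\log_2p_i\rfloor$, define the integral $A_i$-lattice
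$$M_i=(\mathbb Z^{\mathbb F_{p_i}})^{\oplus J_i}\oplus C_1\oplus C_2\oplus C_4\oplus\dots\oplus C_{2^{J_i-1}}.$$
For $S\subset[r]$, put
$$\Lambda_S=\bigotimes_{i\in S}M_i\otimes\bigotimes_{i\notin S}\mathbb Z[A_i],\qquad V_S=\Lambda_S\otimes\mathbb R .$$
By (2), the logarithm of the Gram determinant of $M_i$ lies between $0$ and $\operatorname{rank}M_i$. Hence
$$0\le h_{\Lambda_S}(V_S)\le r\dim V_S. \tag{8}$$

The space $M_i\otimes\mathbb R$ consists of $J_i$ trivial summands and $2J_i$ copies of $W_{p_i}$. So $V_S=\bigoplus_{T\subset S}V_{S,T}$, where $V_{S,T}$ uses the trivial part for $i\in T$ and the $W$-part for $i\in S\setminus T$. Write $p_T=\prod_{i\in T}p_i$, and similarly for other quantities indexed by $i$.

**Lemma 6.** *Let $\mathsf e$ be a projection, and put $k_T=\dim\mathsf eV_{S,T}$. Then*
$$h_{\Lambda_S}(\mathsf eV_S)\ge\sum_{T\subset S}k_T\left(\log\frac{p_T\dim V_{S,T}}{k_T}-3|S\setminus T|\right), \tag{9}$$
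$$h_{\Lambda_S^*}(\mathsf eV_S)\ge\sum_{T\subset S}k_T\bigl(\log p_T-|S\setminus T|\bigr). \tag{10}$$

*Proof.* The fixed sublattice of $M_i$ is isometric to $(\sqrt{p_i}\,\mathbb Z)^{J_i}$. The projection of $M_i$ to the $W$-part is the direct sum of the $C_s$ over the list of $2J_i$ values used in Section 4.

Extend a basis of each fixed sublattice to a basis of $M_i$, and take tensor products. Apply (H2), ordering the sets $T$ by decreasing size. The lattice attached to $T$ is a direct sum of lattices
$$\sqrt{p_T}\ \bigotimes_{i\in S\setminus T}C_{s_i}\otimes\mathbb Z^Y,\qquad Y=\prod_{i\notin S}A_i,$$
in which the tuples $\mathbf s$ occur in the proportions of Lemma 5. The projection $\mathsf e$ cuts out the same subspace in each summand. This subspace is invariant under right translations of $Y$. Lemma 5 now gives (9).

The dual $M_i^*$ has the same fixed sublattice. Its projection to the $W$-part is $C_0^{\oplus J_i}\oplus\bigoplus_{0\le l<J_i}C_{2^l}^*$. By (2), the logarithm of its Gram determinant, divided by its rank, is
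$$-\frac{(2^{J_i+1}-2)\log p_i}{2J_i(p_i-1)}\ge-1.$$
The full affine group is doubly transitive, so it acts absolutely irreducibly on $W_{p_i}$. Signed permutations act absolutely irreducibly on $\mathbb R^Y$. Thus (H3) applies to every tensor product summand. Averaging over the summands and using (H2) gives (10). ∎

### 5.2. Multiplicities

Put $\beta=2^{-r/100}$, $\kappa=1/\lceil L^2\rceil$ and $\theta_i=q_i/2$. Since $P$ is large and $a\ge4000L$,
$$P^{1/2}\le\theta_i\le P/2,\qquad(1+\kappa)^rP^{8\kappa r}\le\beta^{-1/3},\qquad\kappa^{18r/L}\ge\beta,\qquad\sigma\ge\beta^{1/4}. \tag{11}$$
Define
$$w_\emptyset=1,\qquad w_S=\beta\kappa^{|S|}+\beta^5\,\mathbf 1[S=[r]]\quad(S\ne\emptyset).$$
The second term produces the gain in (b). The first term is needed for Lemma 7. By (11), $\sum_{S\ne\emptyset}w_S\le\beta^{1/2}$. Set
$$d_0=\kappa^{-r}\beta^{-5}\prod_i2J_ip_iq_i,\qquad n_S=\frac{d_0w_S}{\prod_{i\in S}2J_ip_i\prod_{i\notin S}p_iq_i}\in\mathbb N,$$
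$$\Lambda=\bigoplus_S\Lambda_S^{\oplus n_S},\qquad V_0=\Lambda\otimes\mathbb R,\qquad d=\dim V_0 .$$

For $\chi=\bigotimes\chi_i$, let $T_\chi=\{i:\chi_i\text{ is trivial}\}$ and $N_\chi=\{i:\chi_i(1)>1\}$. The $\chi$-isotypic part of $V_S^{\oplus n_S}\otimes\mathbb C$ has dimension $d_0\mu(\chi)F_S(\chi)$, where
$$F_S(\chi)=w_S\,\theta_{S\cap T_\chi}\,\mathbf 1[S\subset T_\chi\cup N_\chi].$$
To check this, divide the isotypic dimensions in $M_i\otimes\mathbb C$ by $2J_ip_i$. Each nonlinear character gives $q_i/p_i$, which is its weight in the regular representation of $A_i$. The trivial character gives $1/(2p_i)$, which is $\theta_i$ times its weight.

Put $F=\sum_SF_S$. Then $F_\emptyset=1$, $1\le F\le P^r$ and $\mathbb E_\chi F_S\le w_S$. Therefore
$$P^r\le|G|\le d_0\le d\le(1+\beta^{1/2})d_0\le P^{3r}. \tag{12}$$
The multiplicity of $\chi$ in $V_0\otimes\mathbb C$ is $d_0\chi(1)F(\chi)/|G|$. Hence
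$$\frac{|G|\dim\operatorname{End}_G(V_0)}{d_0^2}=\mathbb E_\chi F^2\ge\beta^{10}\prod_i\left(1-\frac1{p_i}+\frac{\theta_i^2}{p_iq_i}\right)=2^{-r/10}\prod_i\frac98\left(1-\frac1{p_i}\right)\ge1.04^r .$$
This proves (b).

**Lemma 7.** *For every $\chi$,*
$$\sum_{S\ne\emptyset}F_S\bigl(5|S\setminus T_\chi|+3-|S\cap T_\chi|\log2\bigr)\le1+(F-1)\log F .$$

*Proof.* Consider first the contribution of the terms $\beta\kappa^{|S|}$ in $w_S$. Including $S=\emptyset$ only increases it. Write $S=T\sqcup N$ with $T\subset T_\chi$ and $N\subset N_\chi$. Under the weights $\kappa^{|N|}$, the mean of $|N|$ is at most $\kappa r$. So this contribution is at most
$$\beta(1+\kappa)^{|N_\chi|}\sum_{T\subset T_\chi}\kappa^{|T|}\theta_T\,(5\kappa r+3-|T|\log2).$$
For large $r$, the terms with $|T|\ge8\kappa r$ are negative. By (11), the others total at most $8r\beta(1+\kappa)^rP^{8\kappa r}\le1/2$.

The remaining contribution is either zero or at most $8rF'$, where $F'=\beta^5\theta_{T_\chi}\le F-1$. If $\log F\ge8r$, this is at most $(F-1)\log F$.

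Otherwise $\theta_{T_\chi}\le\beta^{-5}F\le\exp(9r)$, so $|T_\chi|\le18r/L$. The term $S=T_\chi$ and (11) give
$$F\ge\beta\kappa^{|T_\chi|}\theta_{T_\chi}\ge\beta^2\theta_{T_\chi}.$$
Hence $8rF'\le8r\beta^3F\le F/6\le\frac12+(F-1)\log F$. ∎

### 5.3. Rescaling

Define $b(\chi)$ by
$$Fb=z+\sum_{S\ne\emptyset}F_S\bigl(\log q_{S\cap T_\chi}+4|S\setminus T_\chi|-\log F+1\bigr). \tag{13}$$
Since $b(\chi)=b(\bar\chi)$ is real, it defines a self-adjoint operator $b$ on $V_0$ that is scalar on each isotypic component. This operator commutes with $G$ and with $\operatorname{End}_G(V_0)$. Put
$$D=h_\Lambda(V_0)+\operatorname{Tr}b,\qquad\Lambda_0=\exp\bigl((b-D/d)/2\bigr)\Lambda .$$
Then $\Lambda_0$ is $G$-invariant and has covolume one.

We have $\operatorname{Tr}b=d_0\mathbb E_\chi[Fb]$ and $\mathbb E_\chi z=0$. So (8) and (13) give $|D|\le3rL(d-d_0)$. By (11) and (12),
$$|D|/d+\log(d/d_0)\le4rL\beta^{1/2}\le\sigma/2. \tag{14}$$
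Also $b\ge-rL$ by (13), and $\Lambda$ is integral. Nonzero vectors of $\Lambda_0$ therefore have length at least $\exp(-(rL+1)/2)\ge1/d$. With (12), this proves (a).

### 5.4. Verification of (c)

The rescaling preserves every $\operatorname{End}_G(V_0)$-invariant subspace. So a subspace $U$ as in (c) is also rational for $\Lambda$. The algebra $\operatorname{End}_G(V_0)$ is closed under adjoints, and hence commutes with the orthogonal projection onto $U$. By the double centralizer theorem over $\mathbb Q$, and since $\mathbb Q[G]$ acts faithfully, $U=\mathsf eV_0$ for a projection $\mathsf e\ne0,1$.

With $x$ and $\delta$ as in Section 3,
$$k=d_0\mathbb E_\chi[xF],\qquad h_{\Lambda_0}(U)=h_\Lambda(U)+d_0\mathbb E_\chi[xFb]-kD/d. \tag{15}$$

**Case 1: $\delta\le0.9$.** Fix $S\ne\emptyset$ and $T\subset S$. Put $k_{S,T}=n_S\dim\mathsf eV_{S,T}$, and let $I(\chi)=\mathbf 1[S\cap T_\chi=T]$. Then $k_{S,T}=d_0\mathbb E_\chi[xF_SI]$, and
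$$n_Sp_T\dim V_{S,T}=d_0w_S2^{-|T|}\prod_{i\in S\setminus T}(1-1/p_i)\ge d_0w_S2^{-|T|}\exp(-|S\setminus T|).$$
The log-sum inequality gives
$$k_{S,T}\log(k_{S,T}/k)\le d_0\mathbb E_\chi[xF_SI\log(F_S/F)].$$
Where $F_SI\ne0$, we have $F_S=w_S2^{-|T|}q_T$. So the $T$-term of (9), multiplied by $n_S$, is at least
$$k_{S,T}\log(d_0/k)+d_0\mathbb E_\chi\bigl[xF_SI\,(\log F-\log q_T-4|S\setminus T|)\bigr].$$
Adding the corresponding part of $d_0\mathbb E_\chi[xFb]$ from (13) leaves $k_{S,T}\log(d_0/k)+k_{S,T}$.

For $S=\emptyset$, put $k_\emptyset=d_0\delta\le k$. By Lemma 4, the regular summands together with $d_0\mathbb E_\chi[xz]$ contribute at least $k_\emptyset\log(d_0/k)+\sigma k_\emptyset$.

Sum all these contributions. By (14) and (15),
$$h_{\Lambda_0}(U)\ge k\log(d_0/k)+\sigma k-kD/d\ge k\log(d/k)+\sigma k/2 .$$
This suffices, since $\sigma/2\ge\beta^5\ge1/d$.

**Case 2: $\delta>0.9$.** Put $y=1-x$ and $k'=d-k=d_0\mathbb E_\chi[yF]$. By (H1) and (15),
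$$h_{\Lambda_0}(U)=h_{\Lambda^*}((1-\mathsf e)V_0)-d_0\mathbb E_\chi[yFb]+k'D/d .$$
For $S=\emptyset$, apply Lemma 3 to $1-\mathsf e$, noting that $\mathbb E_\chi y<1/10$. For the other $S$, apply (10) to $1-\mathsf e$. Since $p_i/q_i\ge2$, the first two terms on the right total at least
$$d_0\mathbb E_\chi\Bigl[y\Bigl(\log10-z+\sum_{S\ne\emptyset}F_S\bigl(|S\cap T_\chi|\log2+\log F-5|S\setminus T_\chi|-1\bigr)\Bigr)\Bigr].$$
By Lemma 7, the inner sum is at least $2(F-1)-1$. As $z\le0.1$, the coefficient of $y$ is at least $1.2F$. Using (14) and $k\log(d/k)\le k'$, we conclude that
$$h_{\Lambda_0}(U)\ge1.1k'\ge k\log(d/k)+0.1 .$$
This proves (c), and hence Theorem 2. ∎

## 6. Proof of Theorem 1

Let $n$ be large, and let $r$ be the largest multiple of $a$ with $P^{90r}\le n$. Take $G$ and $\Lambda_0$ from Theorem 2. Then $|G|\le d\le n^{1/30}$. Write $n=td+j$ with $0\le j<d$, and put
$$\Gamma=\Lambda_0^{\oplus t}\oplus\mathbb Z^j\subset V=V_0^{\oplus t}\oplus\mathbb R^j,$$
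where $G$ acts trivially on $\mathbb R^j$.

### 6.1. A mean value bound

Let $\Phi=\operatorname{Hom}_G(\Gamma,\Lambda_0)$. For $0\ne x\in\Gamma$, let $U(x)$ be the real span of $\{\varphi(x):\varphi\in\Phi\}$. This subspace is nonzero, rational and $\operatorname{End}_G(V_0)$-invariant. It contains the fixed space $V_0^G$ if $x$ has a nonzero $G$-fixed component. Otherwise it is orthogonal to $V_0^G$.

For $U=U(x)$, put $\widetilde U=U^{\oplus t}\oplus\mathbb R^j$ in the first case, and $\widetilde U=U^{\oplus t}$ in the second. In both cases $\widetilde U=\operatorname{End}_G(V)x$.

Call $x$ *degenerate* if $U(x)\ne V_0$. A nondegenerate vector has trivial stabilizer, because its stabilizer acts trivially on $U(x)=V_0$.

Let $m_0=\dim V_0^G$. For a prime $\ell$, let $S_\ell$ act as $\ell^{-m_0/(tm_0+j)}$ on $V^G$, and as $\ell^{-1/t}$ on its orthogonal complement. Its determinant on $\widetilde U$ is $\ell^{-\dim U}$. Choose $\varphi$ uniformly in $\Phi/\ell\Phi$, and put
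$$\mathcal L_\ell=S_\ell\{x\in\Gamma:\varphi(x)\in\ell\Lambda_0\}.$$
This lattice is $G$-invariant and has covolume at most one. We say that $S_\ell x$ has *type* $U(x)$, and call it degenerate if $x$ is.

**Lemma 8.** *Let $f\ge0$ be bounded, upper semicontinuous and compactly supported on $V$. For any set $\mathcal U$ of types,*
$$\limsup_{\ell\to\infty}\ \mathbb E\sum_{\substack{0\ne v\in\mathcal L_\ell\\ \operatorname{type}(v)\in\mathcal U}}f(v)\le\sum_{U\in\mathcal U}\exp\bigl(-th_{\Lambda_0}(U)/2\bigr)\int_{\widetilde U}f .$$

*Proof.* We first count subspaces. For $k=\dim U$, put $s(U)=h_{\Lambda_0}(U)-k\log(d/k)$. If $s(U)\le H$, then $h_{\Lambda_0}(U)\le H+d$. By Minkowski's second theorem and Theorem 2(a), $U$ is spanned by lattice vectors of length at most $\varrho=d^{3d/2}\exp((H+d)/2)$. There are at most $(2d\varrho+1)^d$ such vectors.

So at most $\exp(d^2(H+d^2))$ subspaces have $s(U)\le H$. Since $t\ge8d^2$, Theorem 2(c) gives the following bound for the sum over proper types:
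$$\sum_{U\ne V_0}e^{-ts(U)/2}\le e^{-t/(4d)}\sum_{H=1}^\infty e^{d^2(H+d^2)-t(H-1)/4}\le\exp\left(2d^4-\frac t{4d}\right). \tag{16}$$

In the rest of this proof, implied constants may depend on $\Gamma$ and $f$, but not on $\ell$ or $U$. If $S_\ell x\in\operatorname{supp}f$, then $|x|=O(\ell^{1/t})$. In fixed integral bases, all minors of the map $\varphi\mapsto\varphi(x)$ are $O(\ell^{d/t})$. For large $\ell$ their absolute values are less than $\ell$, so the rank does not drop modulo $\ell$. Hence
$$\mathbb P(S_\ell x\in\mathcal L_\ell)=\ell^{-\dim U(x)}.$$

The lattice $S_\ell(\Gamma\cap\widetilde U)$ has covolume $\ell^{-\dim U}\exp(th_{\Lambda_0}(U)/2)$. It has a fundamental cell whose diameter tends to zero. Upper Riemann sums therefore give the asserted bound for each single type.

It remains to justify summing over types. Suppose that some $x$ of type $U$ has $S_\ell x\in\operatorname{supp}f$. Apply a fixed basis of $\operatorname{End}_G(\Gamma)$ to $S_\ell x$. These maps commute with $S_\ell$, so we obtain vectors of length $O(1)$ in $S_\ell(\Gamma\cap\widetilde U)$ that span $\widetilde U$. This lattice thus has covering radius $O(1)$. Its number of points in $\operatorname{supp}f$ is $O(1)$ divided by its covolume.

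So the contribution of $U$ is $O(\exp(-th_{\Lambda_0}(U)/2))$, uniformly in large $\ell$. This is summable by (16), and the reverse Fatou lemma applies. ∎

Let $v_l$ be the volume of the unit ball in $\mathbb R^l$. Put $\varepsilon=n^{-1/10}$, and define $R$ by $v_nR^n=1/10$. Stirling's formula gives $v_lR^l\le n(n/l)^{l/2}$ for $1\le l\le n$. If $l=\dim\widetilde U$ and $k=\dim U$, then
$$l\log(n/l)\le tk\log(d/k)+d+d\log n.$$
Apply Lemma 8 and (16). As $\ell\to\infty$, the expected number of degenerate $v\in\mathcal L_\ell$ with $|v|^2\le(1+2\varepsilon)R^2$ has upper limit at most
$$\exp\left(\varepsilon n+2d\log n+2d^4-\frac t{4d}\right)=o(1). \tag{17}$$
Here we used $t/d\ge n^{14/15}/2$. In (17) and below, $o(1)$ refers to $n\to\infty$.

### 6.2. A Gaussian invariant ellipsoid

Let $\mathcal V$ be the space of traceless self-adjoint operators on $V$ that commute with $G$. Give it the Hilbert–Schmidt norm $|\cdot|$, and let $N=\dim\mathcal V$. Since $|G|$ is odd, squaring permutes $G$. The character formula for the symmetric square then gives
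$$N+1=\tfrac12\bigl(\dim\operatorname{End}_G(V)+\dim V^G\bigr).$$
By Theorem 2(b), $|G|N\ge1.04^rn^2/40$. In particular, $N\ge n^{1.9}$. Put
$$K=\frac{|G|N}{\log^4n},\qquad\xi=4\log K\le12\log n .$$
Let $B$ be a centred Gaussian vector in $\mathcal V$ with covariance $(\xi/N)\,\mathrm{Id}$.

For a unit vector $u$, the variance of $\langle Bu,u\rangle$ is at most $\xi/N$. A $1/4$-net of the sphere gives
$$\mathbb P(\|B\|_{\rm op}>\varepsilon)\le2\cdot9^n\exp\bigl(-\varepsilon^2N/(8\xi)\bigr)\le e^{-n}. \tag{18}$$
If $\|B\|_{\rm op}\le\varepsilon$, Taylor expansion and $\operatorname{Tr}B=0$ give
$$\exp\bigl((1-\varepsilon)|B|^2/4\bigr)\le\det(I\pm B)^{-1/2}\le\exp\bigl((1+\varepsilon)|B|^2/4\bigr). \tag{19}$$

On the shell $\Sigma=\{(1+1/n)R^2\le|v|^2\le(1+2\varepsilon)R^2\}$, define the continuous function
$$\psi(v)=\mathbb P\bigl(|\langle Bv,v\rangle|>|v|^2-R^2\bigr).$$
Set $\psi=0$ elsewhere. The event in this definition places $v$ in one of the two sets $\{\langle(I\pm B)v,v\rangle<R^2\}$. By Fubini's theorem, (18) and (19),
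$$\int\psi\le\frac2{10}\left(1-\frac{(1+\varepsilon)\xi}{2N}\right)^{-N/2}+e^{\varepsilon n-n}=\left(\frac15+o(1)\right)K .$$

Apply Lemma 8, (17) and Markov's inequality. For large $\ell$, some realization $\mathcal L$ of $\mathcal L_\ell$ has the following three properties, since their failure probabilities total at most $\sqrt e/10+1/5+o(1)<1$:

1. no nonzero $v\in\mathcal L$ has $|v|^2\le(1+1/n)R^2$;
2. every $v\in\mathcal L\cap\Sigma$ has a $G$-orbit of size $|G|$;
3. $\sum_{v\in\mathcal L}\psi(v)\le K$.

Fix this lattice. Let $\mathcal A$ be the event that $\|B\|_{\rm op}\le\varepsilon$ and that $|\langle Bv,v\rangle|\le|v|^2-R^2$ for all $v\in\mathcal L\cap\Sigma$. Each of the latter conditions defines a symmetric slab in $\mathcal V$, which depends only on the orbit of $v$.

Šidák's inequality states that, under a centred Gaussian measure, a symmetric slab and a symmetric convex set are nonnegatively correlated. See [16, 9]; it is also a special case of [15].

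On $\Sigma$, the standard deviation of $\langle Bv,v\rangle$ is at most $R^2$, while $|v|^2-R^2\ge R^2/n$. Thus $1-\psi(v)\ge1/(2n)$, and so $-\log(1-\psi(v))\le2\log(2n)\psi(v)$. Applying Šidák's inequality once per orbit gives
$$\mathbb P(\mathcal A)\ge\frac12\exp\left(-\frac{2K\log(2n)}{|G|}\right)=\frac12\exp\left(-\frac{2N\log(2n)}{\log^4n}\right).$$
On the other hand, the standard chi-square bound $\mathbb P(\chi^2_N\le(1-u)N)\le\exp(-Nu^2/4)$ gives
$$\mathbb P(|B|^2\le\xi-1)\le\exp\left(-\frac N{576\log^2n}\right)<\mathbb P(\mathcal A).$$
So some $B\in\mathcal A$ has $|B|^2>\xi-1$.

For this $B$, consider the ellipsoid $\mathcal E=\{v:\langle(I+B)v,v\rangle<R^2\}$. It contains no nonzero point of $\mathcal L$. Property 1 excludes points inside the inner boundary of $\Sigma$, and the slab conditions exclude points of $\Sigma$. Longer vectors are excluded because $(1-\varepsilon)(1+2\varepsilon)\ge1$. By (19),
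$$\operatorname{vol}\mathcal E\ge\tfrac1{10}\exp\bigl((1-\varepsilon)(\xi-1)/4\bigr)\ge K/20 .$$

The translates of $\mathcal E/2$ by $\mathcal L$ are disjoint, and a linear map turns them into a lattice sphere packing. Since $\operatorname{covol}\mathcal L\le1$,
$$\Delta_n\ge\frac K{20}\,2^{-n}\ge\frac{1.04^r\,n^2}{800\log^4n}\,2^{-n}.$$
Finally, $r\ge\log n/(90\log P)-a$. Theorem 1 follows with $c=\log(1.04)/(100\log P)$. ∎

## References

1. E. B. Abuya, N. Gargava, Y. Zhao, *Stochastically evolving ellipsoids with symmetries*, arXiv:2606.05105.
2. S. Boucheron, G. Lugosi, P. Massart, *Concentration Inequalities*, Oxford University Press, 2013.
3. M. Campos, M. Jenssen, M. Michelen, J. Sahasrabudhe, *A new lower bound for sphere packing*, arXiv:2312.10026.
4. M. Craig, *Extreme forms and cyclotomy*, Mathematika 25 (1978).
5. S. Fujishige, *Lexicographically optimal base of a polymatroid with respect to a weight vector*, Math. Oper. Res. 5 (1980).
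6. N. Gargava, M. Gröbner, M. Simkin, *A cyclotomic gluing construction for lattice sphere packings*, arXiv:2610.12619.
7. N. Gargava, V. Serban, M. Viazovska, I. Viglino, *Integral matrices of fixed rank over number fields*, arXiv:2510.11673.
8. O. Geil, T. Høholdt, *Footprints or generalized Bezout's theorem*, IEEE Trans. Inform. Theory 46 (2000).
9. A. Giannopoulos, *On some vector balancing problems*, Studia Math. 122 (1997).
10. D. Grayson, *Reduction theory using semistability*, Comment. Math. Helv. 59 (1984).
11. D. R. Heath-Brown, *Artin's conjecture for primitive roots*, Quart. J. Math. Oxford (2) 37 (1986).
12. B. Klartag, *Lattice packing of spheres in high dimensions using a stochastically evolving ellipsoid*, Invent. Math. (2026); arXiv:2504.05042.
13. R. Lyons, *Determinantal probability measures*, Publ. Math. IHÉS 98 (2003).
14. C. A. Rogers, *Existence theorems in the geometry of numbers*, Ann. of Math. 48 (1947).
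15. T. Royen, *A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions*, Far East J. Theor. Stat. 48 (2014).
16. Z. Šidák, *Rectangular confidence regions for the means of multivariate normal distributions*, J. Amer. Statist. Assoc. 62 (1967).
17. A. Venkatesh, *A note on sphere packings in high dimension*, Int. Math. Res. Not. (2013).
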